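\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Gin}{\mathrm{Gin}}
\newcommand{\OP}{O_{\mathbb{P}}}
\newcommand{\oP}{o_{\mathbb{P}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spec}{spec}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\title{On the spectral radii of heavy-tailed random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study $n\times n$ matrices with independent and identically distributed symmetric entries of tail index $\alpha\in(0,2)$, hence of infinite variance, and we determine both ends of their spectrum. The spectral radius is equivalent in probability to $(n\log n)^{1/\alpha}$. This is far below the operator norm, of order $n^{2/\alpha}$, and slightly above a typical eigenvalue, of order $n^{1/\alpha}$. The eigenvalues closest to the origin are of order $n^{1/\alpha-1/2}$ and converge, after an explicit dilation, to the infinite Ginibre point process. This gives the limit law of the inner spectral radius. Both problems are treated by inversion. The spectral radius becomes a zero-free disc for the reciprocal characteristic polynomial, which is governed by long cycles. The small eigenvalues become the large eigenvalues of the inverse matrix, which behave like those of a ratio of two Ginibre matrices. The Gaussian randomness comes from the rare rows that contain no large entry.
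\end{abstract}
\maketitle

{\footnotesize\tableofcontents}

\section{Introduction}

The spectral radius of an $n\times n$ matrix with independent and identically distributed (i.i.d.) centered entries of unit variance is equivalent to $\sqrt n$. The upper bound was proved under additional moment assumptions in \cite{Geman,BaiYin,BCCT}, and without them in \cite{BCGZ}. This paper deals with infinite variance, when the tail of the entries decays like $t^{-\alpha}$ with $0<\alpha<2$. For such \emph{L\'evy matrices}, Bordenave, Caputo and Chafa\"i \cite{BCC} showed that the empirical law of the eigenvalues divided by $n^{1/\alpha}$ has a limit with unbounded support. The operator norm is of order $n^{2/\alpha}$, see \cite{ABP}. These facts place the spectral radius somewhere between $n^{1/\alpha}$ and $n^{2/\alpha}$. To our knowledge its order of magnitude was not known, nor was any local statistic of the eigenvalues. We find the spectral radius to first order, and the local statistics at the origin.

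For a square matrix $M$, let $\spec(M)$ be the multiset of its eigenvalues, and set
\[
\mu_M=\sum_{\lambda\in\spec(M)}\delta_\lambda,\qquad
\rho_{\max}(M)=\max_{\lambda\in\spec(M)}|\lambda|,\qquad
\rho_{\min}(M)=\min_{\lambda\in\spec(M)}|\lambda|.
\]
We call $\rho_{\max}$ the \emph{spectral radius} and $\rho_{\min}$ the \emph{inner spectral radius}. The singular values are listed in increasing order, $\sigma_1(M)\leq\sigma_2(M)\leq\cdots$.

\subsection{Main results}

We treat together the real case $(\F,\beta,\mathbb U)=(\R,1,\{\pm1\})$ and the complex case $(\F,\beta,\mathbb U)=(\C,2,\{\pm1,\pm\ii\})$. Let $X$ be an $n\times n$ matrix whose entries are independent copies of a random variable $\xi\in\F$ satisfying the following conditions.
\begin{enumerate}[label=(C\arabic*)]
\item\label{C1} \emph{Density and symmetry.} The law of $\xi$ has a bounded density on $\F$, and $\omega\xi$ has the law of $\xi$ for all $\omega\in\mathbb U$.
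\item\label{C2} \emph{Heavy tail.} For some $\alpha\in(0,2)$, the density $\varphi$ of $|\xi|$ satisfies $t^{\alpha+1}\varphi(t)\to\alpha$ as $t\to\infty$.
\end{enumerate}
In particular $t^\alpha\P(|\xi|>t)\to1$, the function $\varphi$ is bounded, and $X$ is almost surely invertible.

\begin{example}
Up to a dilation, these conditions hold for the symmetric real and the isotropic complex $\alpha$-stable laws, for the symmetric Pareto laws, and for the Student laws with $\alpha$ degrees of freedom.
\end{example}

\begin{theorem}[Spectral radius]\label{th:outer}
Under \ref{C1}--\ref{C2},
\[
\frac{\rho_{\max}(X)}{(n\log n)^{1/\alpha}}\xrightarrow[n\to\infty]{\P}1.
\]
\end{theorem}

Let $\Gin_\infty^\beta$ be the infinite real or complex Ginibre point process, recalled in Section \ref{se:gauss}, and set
\begin{equation}\label{eq:kappa}
\kappa=\Gamma\Bigl(1+\frac2\alpha\Bigr)\Bigl(\frac{\Gamma(1+\alpha/2)}{\Gamma(1-\alpha/2)}\Bigr)^{1/\alpha}.
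\end{equation}

\begin{theorem}[Local statistics at the origin and inner spectral radius]\label{th:inner}
Under \ref{C1}--\ref{C2},
\[
\mu_{\kappa n^{1/2-1/\alpha}X}\xrightarrow[n\to\infty]{\dd}\Gin_\infty^\beta.
\]
In the complex case, if ${(\gamma_k)}_{k\geq1}$ are independent with $\gamma_k\sim\mathrm{Gamma}(k,1)$, then
\[
\kappa\,n^{1/2-1/\alpha}\rho_{\min}(X)\xrightarrow[n\to\infty]{\dd}\sqrt{\min_{k\geq1}\gamma_k}.
\]
\end{theorem}

The limit is the one of the Gaussian case, and $\alpha$ enters only through the scale. For light tails, the local statistics in the bulk were shown to be universal in \cite{MO}, and under $4+\varepsilon$ moments in \cite{Osman}. For symmetric L\'evy matrices, GOE statistics were obtained in \cite{ALY}.

Theorem \ref{th:inner} rests on the next result. In it, ${(\chi_k)}_{k\geq1}$ is the limit of the rescaled small singular values of a Gaussian matrix, see Section \ref{se:gauss}.

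\begin{theorem}[Hard edge]\label{th:hard}
Under \ref{C1}--\ref{C2}, let $s_k=(\kappa n^{1-1/\alpha}\sigma_k(X))^{-1}$ for $k\leq n$ and $s_k=0$ for $k>n$. Then ${(s_k^2)}_{k\geq1}$ converges in law in $\ell^1$ to ${(\chi_k^{-2})}_{k\geq1}$. Moreover, for each fixed $k$, the left and right unit singular vectors associated with $\sigma_k(X)$ satisfy $\|u_k\|_4^4+\|v_k\|_4^4=\OP(n^{-1}\log^2n)$.
\end{theorem}

The limit law of $\sigma_1$ was obtained by Louvaris \cite{Louvaris} for real stable entries and almost every $\alpha$, using Dyson Brownian motion. Theorem \ref{th:hard} covers every $\alpha\in(0,2)$ and all the small singular values jointly, with a different proof.

One step in the proof of Theorem \ref{th:inner} draws on an idea of Chafa\"i, Garc\'ia-Zelada and Xu \cite{CGZX}. They study the ratio of two independent light-tailed matrices, and they use the inversion $z\mapsto1/z$ to exchange its extreme eigenvalues with its local statistics at the origin. Their model is invariant under this map. Ours is not, but passing to $X^{-1}$ still turns its small eigenvalues into large ones. For Theorem \ref{th:outer}, we locate the zero of $\det(I-zX)$ closest to the origin, by expanding this determinant over cycles. For Theorem \ref{th:inner}, we show that the large eigenvalues of $X^{-1}$ behave like those of a ratio of two Ginibre matrices. The main observation there is that $X$ contains a few rows with no large entry. These rows obey the central limit theorem although $\xi$ does not, and they suffice to randomize the bottom of the spectrum.

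Theorem \ref{th:outer} is proved in Section \ref{se:outer}, Theorem \ref{th:inner} in Section \ref{se:inner}, and Theorem \ref{th:hard} in Section \ref{se:hard}. Section \ref{se:forms} contains two lemmas on quadratic forms.

\subsection{Comments and open problems}

\subsubsection{Origin of the logarithm}
If $v$ is a fixed vector and the entries are stable, then $\|Xv\|_\alpha^\alpha/\|v\|_\alpha^\alpha$ is a sum of $n$ copies of $|\xi|^\alpha$, which is close to $n\log n$. This identity governs products of \emph{independent} stable matrices, see Cohen and Newman \cite{CN}. Theorem \ref{th:outer} says that the powers of a single matrix grow at the same rate.

\subsubsection{Borrowed tools}
The reciprocal characteristic polynomial and its second moment come from \cite{BCGZ}. Counting cycles under a constraint on their subpaths is a technique from the minimum mean cycle problem \cite{MW}. The population of paths in Lemma \ref{le:front} is a variant of the exponential model of \cite{BDMM}. Reading the small singular values on a few rows is an idea of Tao and Vu \cite{TV}. For ratios of matrices with finite variance, Vianna \cite{Vianna} derives the local statistics from a determinant built on the hard edge. Lemma \ref{le:shuffle} is in that spirit, with a random permutation in place of the second matrix. The equations of Lemma \ref{le:rect} are those of \cite{BCC} at the origin, and the Gaussian representation of heavy-tailed quadratic forms appears in \cite{BG}.

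\subsubsection{Symmetry}
The lower bound in Theorem \ref{th:outer} does not use the symmetry of $\xi$. When $\alpha<1$ the upper bound does not need it either: replace $W_c^2$ by $W_c$ in Lemma \ref{le:cycles}, and then use the triangle inequality.

\subsubsection{What remains open}
We do not obtain the fluctuations of $\rho_{\max}(X)$. We also do not treat the local statistics at points $z\neq0$ on the scale $n^{1/\alpha}$. We expect Ginibre statistics there as well, but our proof uses the invariance of $X$ under permutations of its columns, which $X-zI$ does not have.

\subsection{Conventions and notation}

Point processes converge in law for the vague topology. We write $\oint_{|z|=r}$ for the average over a circle, $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm, and $M^+$ for the pseudo-inverse. The statement $U_n=\OP(a_n)$ means that $U_n/a_n$ is tight, and $U_n=\oP(a_n)$ that $U_n/a_n\to0$ in probability. ``With high probability'' means with probability $1-o(1)$. The constants $c,C>0$ depend only on the law of $\xi$, unless stated otherwise.

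\section{The Gaussian ensembles}\label{se:gauss}

Let $G_n$ be an $n\times n$ Ginibre matrix: its entries are i.i.d.\ standard Gaussian in $\F$, with $\E|(G_n)_{11}|^2=1$.

\subsection{Eigenvalues near the origin}
The process $\mu_{G_n}$ converges in law to a limit $\Gin^\beta_\infty$. For $\beta=1$ the limit is Pfaffian \cite{BS}. For $\beta=2$ it is determinantal, with kernel $\pi^{-1}\exp(z\bar w-|z|^2/2-|w|^2/2)$, and the squared moduli of its points form a set with the law of $\{\gamma_k:k\geq1\}$, see \cite{Kostlan,HKPV}.

\subsection{Small singular values}
By \cite[Theorem 1]{RR}, the sequence ${(\sqrt n\sigma_k(G_n))}_{k\geq1}$ converges, in the sense of finite-dimensional laws, to a sequence ${(\chi_k)}_{k\geq1}$ of positive random variables. If $Y$ is obtained from an $n\times n$ matrix $M$ by deleting $m$ rows, Cauchy interlacing gives
\begin{equation}\label{eq:interlace}
\sum_{k>m}\sigma_k(M)^{-2}\leq\Tr(YY^*)^{-1}.
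\end{equation}
For $M=G_n$ and $m\geq2$, the right-hand side is the trace of an inverse Wishart matrix, and its mean is at most $n/(m-1)$. Therefore
\begin{equation}\label{eq:gaussl1}
{\bigl(n^{-1}\sigma_k(G_n)^{-2}\bigr)}_{k\geq1}\xrightarrow[n\to\infty]{\dd}{(\chi_k^{-2})}_{k\geq1}\quad\text{in }\ell^1.
\end{equation}

\subsection{The spherical ensemble}
Let $G'_m$ be an independent copy of $G_m$. The law of the spectrum of $G_m^{-1}G_m'$ is invariant by inversion. In the complex case, its large eigenvalues divided by $\sqrt m$ thus converge to the inverses of the points of $\Gin_\infty^2$, see \cite{CGZX}. This spectrum also has the law of $\spec(DG'_m)$, where $D$ is the diagonal matrix of the singular values of $G_m^{-1}$. The proof of Theorem \ref{th:inner} recovers these two factors inside $X^{-1}$. Theorem \ref{th:hard} provides $D$, and Lemma \ref{le:shuffle} provides $G_m'$.

\section{Proof of Theorem \ref{th:outer}}\label{se:outer}

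Let $\ell(u)=\alpha^{-1}t^{\alpha+1}\varphi(t)$ with $t=\ee^{u/\alpha}$. This function is bounded, tends to $1$ at $+\infty$, and tends to $0$ at $-\infty$. Hence
\[
\Lambda(L):=\sup_{a\in\R}\int_a^{a+L}\ell(u)\,\dd u\leq(1+o(1))L\qquad\text{as }L\to\infty.
\]
Given $h>0$, attach to each directed edge $e=(i,j)$ the variable $T_e=\log(|X_e|^\alpha/h)$, which has density
\begin{equation}\label{eq:tilt}
t\mapsto h^{-1}\ee^{-t}\ell(t+\log h).
\end{equation}
A \emph{path} of length $k\geq1$ is a sequence $(i_0,\dots,i_k)$ of distinct indices. A \emph{cycle} is defined in the same way, except that $i_k=i_0$. In both cases the edges $e_j=(i_{j-1},i_j)$ are distinct, so the variables $T_j=T_{e_j}$ are i.i.d. We set $Z_0=0$ and $Z_j=T_1+\dots+T_j$. The \emph{weight} of a cycle $c$ is $W_c=\prod_j|X_{e_j}|h^{-1/\alpha}=\ee^{Z_k/\alpha}$.

\subsection{Upper bound}
Fix $\delta\in(0,1)$ and take $h=(1+2\delta)n\log n$.

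\begin{lemma}\label{le:cycles}
The sum of $W_c^2$ over all cycles tends to $0$ in probability.
\end{lemma}

Expand $q(z)=\det(I-zh^{-1/\alpha}X)$ over the families of vertex-disjoint cycles. Multiply the entries of $X$ by independent uniform signs, which does not change its law. Distinct families have distinct edge sets, so their terms are orthogonal with respect to the signs. Consequently
\[
\E_{\mathrm{signs}}\oint_{|z|=1}|q(z)-1|^2\leq\exp\Bigl(\sum_cW_c^2\Bigr)-1=\oP(1).
\]
Thus $q\to1$ in probability, uniformly on $\{|z|\leq1-\delta\}$. With high probability $q$ has no zero in this disc, so $\rho_{\max}(X)\leq h^{1/\alpha}/(1-\delta)$. Since $\delta$ is arbitrary, this is the upper bound.

\begin{proof}[Proof of Lemma \ref{le:cycles}]
Let $L=(1+\delta)\log n$. For every constant $C$, the ratio $n(\Lambda(L)+C)/h$ is eventually bounded by a constant smaller than $1$. This makes all the series below converge.

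Let $\mathcal E$ be the event that $Z_k\leq L$ for every path and every cycle. If it fails, consider a shortest path or cycle with $Z_k>L$. By minimality, $0<Z_j\leq L$ for $1\leq j<k$. Integrating \eqref{eq:tilt} in the variables $Z_1,\dots,Z_k$ gives
\[
\P(\mathcal E^c)\leq\sum_{k\geq1}n^{k+1}h^{-k}\Lambda(L)^{k-1}\|\ell\|_\infty\ee^{-L}=O(n^{-\delta}).
\]

Consider a cycle with $Z_k>0$. By the cycle lemma, its starting point can be chosen so that all $Z_j\geq0$. On $\mathcal E$ they all lie in $[0,L]$. The probability that $\mathcal E$ holds and such a cycle exists is therefore at most
\[
\sum_{k\geq1}n^kh^{-k}\Lambda(L)^{k-1}\|\ell\|_\infty=O(1/\log n).
\]

Consider now a cycle with $Z_k\leq0$. Its starting point can be chosen so that $Z_k=\min_{j\leq k}Z_j$. Put $D_j=Z_j-\min_{i\leq j}Z_i$, so that $D_j=(D_{j-1}+T_j)^+$. On $\mathcal E$ we have
\[
D_{j-1}+T_j\leq L\quad(j<k),\qquad D_{k-1}+T_k\leq0,\qquad Z_k=-\sum_{j=1}^k(D_{j-1}+T_j)^-.
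\]
Let $\gamma=2/\alpha-1>0$. The factors $\ee^{-t}$ in \eqref{eq:tilt} turn $W_c^2=\ee^{2Z_k/\alpha}$ into $\prod_j\exp(-\gamma(D_{j-1}+T_j)^-)$. Integrate $T_k$ first, which gives at most $h^{-1}\|\ell\|_\infty/\gamma$. Then integrate $T_{k-1},\dots,T_1$, each of which gives at most $h^{-1}(\Lambda(L)+\|\ell\|_\infty/\gamma)$. Hence
\[
\E\Bigl[\mathbf 1_{\mathcal E}\sum_{c:\,W_c\leq1}W_c^2\Bigr]\leq C\sum_{k\geq1}n^kh^{-k}(\Lambda(L)+C)^{k-1}=O(1/\log n).\qedhere
\]
\end{proof}

\subsection{Lower bound}
Fix $\delta\in(0,1/10)$ and a constant $K_0$, to be chosen later. Take
\[
h=(1-3\delta)n\log n,\qquad r=\ee^{-5\delta}h^{1/\alpha},\qquad k=\lceil K_0\log n\rceil,\qquad J=[n^{\delta-1},n^{-\delta}].
\]
A path of length $k$ is \emph{admissible} if $i_0=1$ and $\ee^{Z_j}\in J$ for $1\leq j\leq k$.

\begin{lemma}\label{le:front}
With high probability there is an admissible path.
\end{lemma}

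Close any path of length $k$ into a cycle $c$ by adding the edge $e_{k+1}=(i_k,i_0)$. We must check that this cycle is not cancelled in the determinant. Define
\[
P_{k+1}(z)=\det(I-X/z),\qquad P_{j-1}=\partial P_j/\partial X_{e_j}\quad(1\leq j\leq k+1).
\]
Then $P_0=\pm z^{-k-1}\det(I-X'/z)$, where $X'$ is the principal submatrix indexed by the vertices outside $c$. Each $P_j$ is a nonzero polynomial in the entries, so almost surely it is nonzero for almost every $z$ with $|z|=r$. A determinant is affine in each entry. Hence $P_j=(X_{e_j}+u_j)P_{j-1}$, where $u_j=u_j(z)$ does not depend on $X_{e_j},\dots,X_{e_{k+1}}$. Set
\[
g(s)=\max\bigl(1,|1-\ee^s|^{-1/2}\bigr),\qquad \Xi_c(z)=\prod_{j=1}^{k+1}g\bigl(\log|u_j/X_{e_j}|\bigr).
\]
Since $|X_{e_j}+u_j|\geq|X_{e_j}|\,\bigl|1-|u_j/X_{e_j}|\bigr|$, we obtain, for $|z|=r$,
\begin{equation}\label{eq:elim}
|\det(I-X/z)|\geq|\det(I-X'/z)|\;\Xi_c(z)^{-2}\prod_{j=1}^{k+1}\frac{|X_{e_j}|}{r}.
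\end{equation}

\begin{lemma}\label{le:cancel}
With high probability, every admissible path satisfies $\oint_{|z|=r}\log\Xi_c\leq2\log n+2\delta k$.
\end{lemma}

By Jensen's formula, $\oint_{|z|=r}\log|\det(I-M/z)|=\sum_{\lambda\in\spec(M)}\log^+(|\lambda|/r)$ for every square matrix $M$. In particular this average is nonnegative for $M=X'$. With high probability all the entries of $X$ have modulus at least $n^{-3}$. Take an admissible path, for which $Z_k\geq-\log n$, and average the logarithm of \eqref{eq:elim}. This yields
\[
\sum_{\lambda\in\spec(X)}\log^+\frac{|\lambda|}r\geq5\delta k-\frac{\log n}\alpha-\log(n^3r)-4\log n-4\delta k\geq\delta k-C\log n,
\]
where $C$ depends only on $\alpha$. The right-hand side is positive if $K_0>C/\delta$. Thus $\rho_{\max}(X)>r$ with high probability. As $\delta$ is arbitrary, Theorem \ref{th:outer} follows. It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{le:front}]
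We construct disjoint sets $V_0,\dots,V_k$ of indices, with weights $w$ such that $1\leq\sum_{v\in V_t}w(v)\leq2$. Start with $V_0=\{1\}$ and $w(1)=1$. For $t\geq1$, each $v\in V_t$ will end a path through $V_0,\dots,V_t$ with $\ee^{Z_j}\in J$ for $1\leq j\leq t$ and $w(v)=\ee^{Z_t}$. In particular $|V_t|\leq2n^{1-\delta}$.

Suppose that $V_0,\dots,V_t$ have been built by looking only at the rows in $V_0\cup\dots\cup V_{t-1}$, and condition on these rows. There remain $(1-o(1))n$ indices $i$ outside $V_0\cup\dots\cup V_t$. For such an $i$ and $v\in V_t$, put $w_{vi}=w(v)|X_{vi}|^\alpha/h$. The event $w_{vi}\in J$ forces $|X_{vi}|^\alpha\geq n^\delta$. By \ref{C2}, uniformly in $v$,
\[
\P(w_{vi}\in J)\leq Cw(v)n^{-\delta},\qquad
\E[w_{vi};\,w_{vi}\in J]=(1+o(1))\frac{w(v)(1-2\delta)\log n}h.
\]
If exactly one $v\in V_t$ has $w_{vi}\in J$, set $w(i)=w_{vi}$. Otherwise set $w(i)=0$. The $w(i)$ are independent and at most $n^{-\delta}$, and
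\[
\E\sum_iw(i)=(1+o(1))\frac{1-2\delta}{1-3\delta}\sum_{v\in V_t}w(v)\in[1+\delta,3]
\]
for large $n$. By Chebyshev's inequality, $\sum_iw(i)\geq1$ with probability $1-O(n^{-\delta})$. In that case we choose for $V_{t+1}$ a set of indices with $w(i)>0$ and total weight in $[1,2]$. A union bound over the $k=O(\log n)$ steps concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:cancel}]
The function $g-1$ is integrable on $\R$. Fix $z$ and a path starting at $1$, and condition on the entries outside $c$. If the path is admissible then $1\leq n\ee^{Z_k}=n\prod_{j\leq k}\ee^{T_j}$. We insert this bound and integrate $X_{e_{k+1}},X_{e_k},\dots,X_{e_1}$ in this order, so that $u_j$ is fixed when $X_{e_j}$ is integrated.

The variable $\log|\xi|$ has a bounded density, so the closing edge contributes at most a constant. For $j\leq k$, admissibility confines $T_j$ to an interval of length $(1-2\delta)\log n$. By \eqref{eq:tilt},
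\[
\E_{X_{e_j}}\Bigl[\ee^{T_j}g\bigl(\log|u_j/X_{e_j}|\bigr);\ \ee^{Z_j}\in J\Bigr]\leq\frac{\Lambda((1-2\delta)\log n)+C}h\leq\frac{\ee^{2\delta}}n
\]
for large $n$. There are at most $n^k$ paths, hence
\[
\E\sum_{\text{admissible paths}}\ \oint_{|z|=r}\Xi_c\leq Cn\,\ee^{2\delta k}.
\]
By Markov's inequality, the sum is at most $n^2\ee^{2\delta k}$ with high probability. We conclude with $\oint\log\Xi_c\leq\log\oint\Xi_c$.
\end{proof}

\section{Proof of Theorem \ref{th:inner}}\label{se:inner}

Let $\Omega$ be the random $n\times n$ matrix defined by $(\Omega v)_i=\omega_iv_{\pi(i)}$. Here $\pi$ is a uniform permutation, the $\omega_i$ are uniform in $\mathbb U$, and all these variables are independent.

\begin{lemma}[Shuffling]\label{le:shuffle}
Let $M_n$ be random $n\times n$ matrices over $\F$, independent of $\Omega$, with singular value decompositions $M_n=\sum_ks_ku_kv_k^*$, $s_1\geq s_2\geq\cdots$. Assume that ${(s_k^2)}_{k\geq1}$ converges in law in $\ell^1$, and that $n\|u_k\|_4^4\|v_l\|_4^4\to0$ in probability for all fixed $k,l$. Then
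\[
f_n(w)=\det(I-w\sqrt n\,\Omega M_n)
\]
converges in law, for the topology of local uniform convergence. The limit law depends only on the limit law of ${(s_k^2)}_{k\geq1}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{th:inner}]
Take $M_n=(\kappa n^{1-1/\alpha}X)^{-1}$. By \ref{C1}, the matrix $\Omega M_n$ has the law of $M_n$. Hence the zeros of $f_n$ have the law of $\spec(\kappa n^{1/2-1/\alpha}X)$. The assumptions of Lemma \ref{le:shuffle} hold by Theorem \ref{th:hard}.

They also hold for $M_n=G_n^{-1}/\sqrt n$, by \eqref{eq:gaussl1} and because the singular vectors of $G_n$ are uniform on the sphere. In this case the zeros of $f_n$ have the law of $\spec(G_n)$. The limit law of ${(s_k^2)}_{k\geq1}$ is the same in both cases, hence so is the limit law of $f_n$. Since $f_n(0)=1$, Hurwitz's theorem shows that the two zero processes converge to the same limit, which must be $\Gin_\infty^\beta$. Finally, the smallest modulus is a continuous function of a point configuration, and its law under $\Gin_\infty^2$ was given in Section \ref{se:gauss}.
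\end{proof}

\begin{proof}[Proof of Lemma \ref{le:shuffle}]
By Skorokhod's representation and conditioning, we may assume that the $M_n$ are deterministic and that the convergences are ordinary ones. Let $M_{n,r}=\sum_{k\leq r}s_ku_kv_k^*$, and let $f_{n,r}$ be the corresponding determinant.

The coefficient of $w^k$ in $f_n$ is $(-\sqrt n)^k\sum_{|S|=k}\det(\Omega M_n)_{S,S}$. The term indexed by $S$ equals $\pm\prod_{i\in S}\omega_i$ times the minor of $M_n$ with rows $\pi(S)$ and columns $S$. These terms are orthogonal, and $\pi(S)$ is uniform. The coefficient of $w^k$ in $f_n-f_{n,r}$ therefore has second moment
\[
n^k\binom nk^{-1}\bigl\|\wedge^kM_n-\wedge^kM_{n,r}\bigr\|_{\HS}^2
\leq\ee^kk!\bigl(e_k(s_1^2,\dots,s_n^2)-e_k(s_1^2,\dots,s_r^2)\bigr),
\]
where $e_k$ is the elementary symmetric polynomial. Fix $R>0$, put $\tau=\ee R^2$, and write $k!=\int_0^\infty t^k\ee^{-t}\dd t$. Summing over $k$,
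\[
\E\oint_{|w|=R}|f_n-f_{n,r}|^2\leq\Bigl(\sum_{j>r}s_j^2\Bigr)\int_0^\infty\tau t\,\ee^{-t}\prod_{j\geq1}(1+\tau ts_j^2)\,\dd t.
\]
By the convergence in $\ell^1$, there is $r_0$ such that $\tau\sum_{j>r_0}s_j^2\leq1/2$ for all $n$. The product is then at most $(1+\tau ts_1^2)^{r_0}\ee^{t/2}$, so the integral is bounded in $n$. The right-hand side thus tends to $0$ as $r\to\infty$, uniformly in $n$.

Next, $f_{n,r}(w)=\det(I_r-wN\operatorname{diag}(s_1,\dots,s_r))$, where
\[
N_{ab}=\sqrt n\sum_{i=1}^n\omega_i\,\overline{v_a(i)}\,u_b(\pi(i)),\qquad1\leq a,b\leq r.
\]
Given $\pi$, the matrix $N$ is a sum of independent centered terms. The conditional covariance $\E[N_{ab}\overline{N_{cd}}\mid\pi]$ has mean $\delta_{ac}\delta_{bd}$. Its variance tends to $0$, by the assumption on the $\ell^4$ norms and the inequality $\operatorname{Var}\sum_ip_iq_{\pi(i)}\leq\|p\|_2^2\|q\|_2^2/(n-1)$. In the complex case $\E[N_{ab}N_{cd}\mid\pi]=0$. The sum of the fourth moments of the terms of $N_{ab}$ has mean $n\|v_a\|_4^4\|u_b\|_4^4\to0$. By Lyapunov's theorem, $N$ converges in law to $G_r$.

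So for each $r$, the law of $f_{n,r}$ has a limit that depends only on the limits of $s_1,\dots,s_r$. By the uniform approximation above, these laws form a Cauchy sequence in $r$ for the Prokhorov distance, and the law of $f_n$ converges to their limit.
\end{proof}

\section{Proof of Theorem \ref{th:hard}}\label{se:hard}

From now on all the entries are divided by $n^{1/\alpha}$, and we keep the letter $X$ for the normalized matrix. Thus $s_k=1/(\kappa n\sigma_k(X))$. The proof has three steps.
\begin{enumerate}
\item We bound the number of small singular values, and we show that the corresponding singular vectors are spread out (Lemma \ref{le:apriori}).
\item We delete $m\gg1$ rows, and we compute the trace of the inverse Gram matrix of the remaining ones (Lemma \ref{le:rect}). This gives the constant $\kappa$.
\item We choose the deleted rows among those with no large entry, and we replace them by Gaussian rows.
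\end{enumerate}

Let $Y$ be a $p\times q$ matrix of independent normalized entries, with $n-o(n)\leq p\leq q\leq n$, and let $m=q-p$. For $u\geq1$, set $\eta=u/n$ and
\[
A=\eta^2(Y^*Y+\eta^2)^{-1},\qquad B=\eta^2(YY^*+\eta^2)^{-1}.
\]
These matrices lie between $0$ and $I$, they increase with $u$, and $\Tr A=\Tr B+m$. We denote their diagonal entries by $a_j$ and $b_i$.

\begin{lemma}[A priori bounds]\label{le:apriori}
If $m\leq u\leq n$ and $u\to\infty$, then $\Tr A=\OP(u)$ and $\sum_ja_j^2+\sum_ib_i^2=\OP(u^2/n)$.
\end{lemma}

\begin{lemma}[Rectangular matrices]\label{le:rect}
Assume that $m\to\infty$. Let $P$ be the orthogonal projection onto $\ker Y$, and let $\Theta=m(\kappa n)^{-2}(Y^*Y)^+$. Then
\[
\Tr\Theta=1+\oP(1),\qquad\|\Theta\|_{\HS}=\oP(1),\qquad\sum_j(P_{jj}+\Theta_{jj})^2=\OP(m^4/n).
\]
\end{lemma}

We first deduce the theorem from these lemmas.

\subsection{Reduction to Gaussian rows}
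Let $Y$ be of size $(n-m)\times n$. By Lemma \ref{le:rect} and a diagonal argument, for each $\delta\in(0,1)$ and each large enough \emph{fixed} $m$, the event
\begin{equation}\label{eq:good}
|\Tr\Theta-1|\leq\delta,\qquad\|\Theta\|_{\HS}\leq\delta,\qquad\sum_j(P_{jj}+\Theta_{jj})^2\leq m^5/n
\end{equation}
has probability at least $1-\delta$ for all large $n$. By \eqref{eq:interlace}, $\sum_{k>m}s_k^2\leq2/m$ with at least this probability. The convergence in $\ell^1$ will thus follow from the convergence of $(s_1,\dots,s_k)$ for each fixed $k$.

\emph{Light rows.} Let $\varepsilon=1/\log\log n$, and call a row \emph{light} if all its entries have modulus at most $\varepsilon$. This has probability $\pi_n\geq\exp(-C\varepsilon^{-\alpha})$, so $n\pi_n\to\infty$. Let $R$ be an $m\times n$ matrix, independent of $Y$, whose rows are independent and conditioned to be light. Stack $Y$ on top of $R$ and permute the rows uniformly. With respect to the law of $X$, the resulting matrix has density
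\[
\binom Nm\Big/\Bigl(\binom nm\pi_n^m\Bigr),
\]
where $N$ is the number of light rows. Under the law of $X$, the variable $N$ is binomial with parameters $(n,\pi_n)$, so this density tends to $1$ in probability. The two laws are therefore at total variation distance $o(1)$. Singular values do not depend on the order of the rows, so we may assume that $X$ consists of $Y$ on top of $R$.

The entries of $R$ are i.i.d.\ and invariant in law under $\mathbb U$. Their variance satisfies $\tau^2\geq c\varepsilon^{2-\alpha}/n$. Hence $R'=R/\tau$ has entries with the same first two moments as a standard Gaussian in $\F$, and
\begin{equation}\label{eq:third}
\E|R'_{11}|^3\leq\varepsilon/\tau\leq C\varepsilon^{\alpha/2}\sqrt n.
\end{equation}

\emph{The inverse.} Fix $Y$ satisfying \eqref{eq:good}. Let $K$ be an $n\times m$ matrix whose columns form an orthonormal basis of $\ker Y$. Multiplying by $X$ on the left, one checks that
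\[
X^{-1}=\begin{pmatrix}Y^+&0\end{pmatrix}+K(RK)^{-1}\begin{pmatrix}-RY^+&I_m\end{pmatrix}.
\]
Divide by $\kappa n$. The first term then has norm at most $(\Tr\Theta/m)^{1/2}\leq(2/m)^{1/2}$. The nonzero squared singular values of the second term are the eigenvalues of
\begin{equation}\label{eq:small}
\frac1mZ^{-1}\Bigl(W+\frac m{(\kappa n\tau)^2}I_m\Bigr)(Z^{-1})^*,\qquad\text{where}\quad Z=R'K,\quad W=R'\Theta R'^*.
\end{equation}
Note that $n\tau\to\infty$.

\emph{Replacement.} Let $\phi_j$ be the $j$-th row of the matrix $\begin{pmatrix}K&\Theta^{1/2}\end{pmatrix}$. Then $\|\phi_j\|^2=P_{jj}+\Theta_{jj}$, and H\"older's inequality with \eqref{eq:good} gives $\sum_j\|\phi_j\|^3\leq C_mn^{-1/2}$. Let $F$ be a smooth compactly supported function of $(Z,W)$, and view it as a function of $R'\begin{pmatrix}K&\Theta^{1/2}\end{pmatrix}$. Its third derivatives, for the Hilbert--Schmidt norm, are bounded uniformly in $n$, because $\|R'\Theta^{1/2}\|_{\HS}^2=\Tr W$ is bounded on the support of $F$. Replace the entries of $R'$ one at a time by standard Gaussians. By Taylor's formula and \eqref{eq:third}, the total change in $\E F(Z,W)$ is at most
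\[
C_{m,F}\bigl(1+\varepsilon^{\alpha/2}\sqrt n\bigr)n^{-1/2}=o(1).
\]
Before and after the replacement, the pair $(Z,W)$ is tight, so both versions have the same subsequential limits. After the replacement, $Z$ has the law of $G_m$ and is almost surely invertible. Thus, in computing the law of the eigenvalues of \eqref{eq:small} up to $o(1)$, we may take $R'$ Gaussian and drop the multiple of $I_m$. This holds uniformly in $Y$ satisfying \eqref{eq:good}.

\emph{The Gaussian computation.} When $R'$ is Gaussian, $Z$ and $W$ are independent because $\Theta K=0$. Moreover the law of $W$ is invariant under conjugation by the orthogonal or unitary group. The eigenvalues in question then have the law of those of $DWD$, where $D$ is independent of $W$ and is the diagonal matrix of the singular values of $G_m^{-1}/\sqrt m$. Since
\[
\E|W_{ab}-\delta_{ab}|^2\leq(\Tr\Theta-1)^2+2\|\Theta\|_{\HS}^2\leq3\delta^2,
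\]
we have $\E[\|DWD-D^2\|_{\HS}^2\mid D]\leq3\delta^2(\Tr D^2)^2$. By \eqref{eq:gaussl1}, $\Tr D^2$ is tight in $m$, and the largest entries of $D$ converge in law to $\chi_1^{-1},\chi_2^{-1},\dots$ Use Weyl's inequalities, and let $n\to\infty$, then $m\to\infty$, then $\delta\to0$. This gives $(s_1,\dots,s_k)\to(\chi_1^{-1},\dots,\chi_k^{-1})$ in law.

\emph{Singular vectors.} We return to the original matrix $X$, and apply Lemma \ref{le:apriori} with $Y=X$ and $u=\log n$. We have just seen that $\sigma_k(X)\leq u/n$ with high probability. On this event $v_kv_k^*\leq2A$ and $u_ku_k^*\leq2B$, so $\|u_k\|_4^4+\|v_k\|_4^4\leq4\sum_ja_j^2+4\sum_ib_i^2$. This completes the proof of Theorem \ref{th:hard}.\qed

\subsection{Proof of Lemma \ref{le:apriori}}
Let $y_j$ be the $j$-th column of $Y$, and let $x_i$ be the adjoint of its $i$-th row. Write $A^{I}$ for the matrix $A$ built from $Y$ without the rows in $I$, and $B^{J}$ for the matrix $B$ built from $Y$ without the columns in $J$. These matrices increase with $I$ and $J$, and each deletion adds a matrix of rank one and trace at most $1$. The Schur complement formula reads
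\begin{equation}\label{eq:schur}
b_i=\frac{\eta^2}{\eta^2+x_i^*A^{i}x_i},\qquad a_j=\frac{\eta^2}{\eta^2+y_j^*B^{j}y_j}.
\end{equation}
The diagonal of $B^j$ dominates that of $B$, and $B^j$ is independent of $y_j$. Lemma \ref{le:tails}(b) therefore gives, for $n^{-1/2}\leq\theta\leq1$ and $\theta nb\geq C_0$,
\begin{equation}\label{eq:up}
\E\Bigl[\sum_ja_j^2;\ \#\{i:b_i\geq b\}\geq\theta n\Bigr]\leq Cn\,\theta^{-4/\alpha}\eta^4b^{-2}.
\end{equation}
The same holds with the roles of $A$ and $B$ exchanged.

Let $v,L\geq1$. If $\Tr A\leq uv$, then $\Tr A^i\leq2uv$. By Lemma \ref{le:tails}(a) and \eqref{eq:schur},
\[
\P\Bigl(\Tr A\leq uv,\ b_i<\frac u{3Lvn}\Bigr)\leq CL^{-\alpha/2}.
\]
By Markov's inequality, the probability that $\Tr A\leq uv$ and fewer than $n/2$ indices $i$ satisfy $b_i\geq u/(3Lvn)$ is also at most $CL^{-\alpha/2}$. Combining this with \eqref{eq:up}, we get
\begin{equation}\label{eq:second}
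\P\Bigl(\Tr A\leq uv,\ \sum_ja_j^2>\frac{L^3(uv)^2}n\Bigr)\leq CL^{-\alpha/2}\qquad\text{provided }u\geq6C_0Lv.
\end{equation}
Since $\Tr B\leq\Tr A$, the same bound holds for $\sum_ib_i^2$. It thus suffices to prove that $\Tr A=\OP(u)$.

Let $u\in[m,n]$ be larger than a suitable constant, let $4\leq v\leq\sqrt u$, and take $L=v^{\alpha/12}$. Suppose that $uv/2<\Tr A\leq uv$ and $\sum_ja_j^2\leq L^3(uv)^2/n$. By the Cauchy--Schwarz inequality, at least $n/(16L^3)$ indices $j$ satisfy $a_j\geq uv/(4n)$. By \eqref{eq:up} with the roles exchanged, the expectation of $\sum_ib_i^2$ on this event is at most
\[
CL^{12/\alpha}\frac{u^2}{v^2n}=\frac{Cu^2}{vn}.
\]
On the same event $\Tr B\geq uv/2-m\geq uv/4$, so $\sum_ib_i^2\geq(uv)^2/(16n)$. The event therefore has probability at most $Cv^{-3}$. Together with \eqref{eq:second}, this shows that $\P(uv/2<\Tr A\leq uv)\leq Cv^{-c}$. Summing over dyadic values of $v$,
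\begin{equation}\label{eq:window}
\P(uv<\Tr A\leq u^{3/2})\leq Cv^{-c}\qquad(v\geq4).
\end{equation}

Finally, let $\psi(u)=\P(\Tr A>u^{3/2})$. This vanishes if $u^{3/2}\geq n$. Otherwise put $u'=u^{6/5}\leq n$, so that $u^{3/2}=u'^{5/4}$. Since $\Tr A$ increases with $u$, the bound \eqref{eq:window} at $u'$ with $v=u'^{1/4}$ gives $\psi(u)\leq Cu'^{-c/4}+\psi(u')$. Iterating, $\psi(u)\to0$ as $u\to\infty$, uniformly in $n$. With \eqref{eq:window}, this proves that $\Tr A=\OP(u)$.\qed

\subsection{Proof of Lemma \ref{le:rect}}
We now take $u=1$, and we rescale by setting $\hat A=(n/m)A$ and $\hat B=mnB$. The same factors are used for the matrices with deleted rows or columns. Then \eqref{eq:schur} becomes
\begin{equation}\label{eq:schurhat}
\hat b_i=\frac1{(mn)^{-1}+x_i^*\hat A^ix_i},\qquad\hat a_j=\frac1{m/n+y_j^*\hat B^jy_j}.
\end{equation}

\emph{Orders of magnitude.} The matrix $A$ increases with $u$, so Lemma \ref{le:apriori} with $u=m$ gives $\Tr\hat A=\OP(n)$ and $\sum_j\hat a_j^2=\OP(n)$. Also $\Tr\hat A\geq n$. By the Cauchy--Schwarz inequality, the proportion of indices $j$ with $\hat a_j\geq1/2$ is bounded away from $0$ in probability. Then \eqref{eq:up}, with the roles exchanged and $b=m/(2n)$, gives $\sum_i\hat b_i^2=\OP(n)$. In particular
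\begin{equation}\label{eq:traces}
\Tr\hat B=\OP(n),\qquad\Tr B=\oP(1),\qquad n^{-1}\Tr\hat A=1+\oP(1).
\end{equation}

\emph{Rows.} We have $\|\hat A^{12}\|_{\HS}^2\leq(n/m)^2(\Tr A+2)=\oP(n^2)$ and $\Tr(\hat A^{12}-\hat A)\leq2n/m$. Lemma \ref{le:lln} therefore applies to the vectors $x_i$ and the matrices $\hat A^I$. Let $S$ and $\zeta(\cdot)$ be as in that lemma. By the previous paragraph, $\zeta(\hat A)$ is bounded away from $0$ and $\infty$ in probability. Apply the lemma to $f(t)=\min(t^{-s},M)$ and let $M\to\infty$, which is allowed because $\sum_i\hat b_i^2=\OP(n)$. With \eqref{eq:schurhat} this gives
\begin{equation}\label{eq:rows}
\frac1n\sum_i\hat b_i^{\,s}=\zeta(\hat A)^{-s}\,\E S^{-s}+\oP(1)\qquad\text{for }s\in\{\alpha/2,1\}.
\end{equation}

\emph{Off-diagonal entries.} The top left $2\times2$ block of $\hat B$ is the inverse of the matrix
\[
\Sigma=\bigl((mn)^{-1}\delta_{ik}+x_i^*\hat A^{12}x_k\bigr)_{1\leq i,k\leq2}.
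\]
Since $\hat A^{12}\geq\hat A^i$, we have $\Sigma_{ii}\geq1/\hat b_i$. Put $r_{ik}=|\hat B_{ik}|^2/(\hat b_i\hat b_k)\leq1$. Then
\[
r_{12}=\frac{|\Sigma_{12}|^2}{\Sigma_{11}\Sigma_{22}}\leq|x_1^*\hat A^{12}x_2|^2\,\hat b_1\hat b_2.
\]
This is $\oP(1)$, by Lemma \ref{le:lln} and because $\hat b_1,\hat b_2$ are tight by exchangeability. Hence $\sum_{i,k}r_{ik}^2=\oP(n^2)$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:spread}
\|\hat B\|_{\HS}^2\leq\Bigl(\sum_{i,k}r_{ik}^2\Bigr)^{1/2}\sum_i\hat b_i^2=\oP(n^2).
\end{equation}

\emph{Columns.} The bounds \eqref{eq:traces} and \eqref{eq:spread} also apply to $Y$ with two columns deleted. Thus $\Tr\hat B^{12}=\OP(n)$ and $\|\hat B^{12}\|_{\HS}=\oP(n)$. The difference $\hat B^{12}-\hat B$ has rank at most $2$ and lies between $0$ and $\hat B^{12}$, so its trace is $\oP(n)$. Lemma \ref{le:lln} therefore applies to the vectors $y_j$ and the matrices $\hat B^J$. By \eqref{eq:rows} with $s=\alpha/2$,
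\[
\zeta(\hat A)\,\zeta(\hat B)=(\E S^{-\alpha/2})^{2/\alpha}+\oP(1),
\]
so $\zeta(\hat B)$ is bounded away from $0$ in probability. Arguing as for \eqref{eq:rows}, we get $n^{-1}\Tr\hat A=\E S^{-1}/\zeta(\hat B)+\oP(1)$. By \eqref{eq:traces}, it follows that $\zeta(\hat B)\to\E S^{-1}$ in probability. Then \eqref{eq:rows} with $s=1$ yields
\[
\frac1n\Tr\hat B\xrightarrow[n\to\infty]{\P}\frac{(\E S^{-1})^2}{(\E S^{-\alpha/2})^{2/\alpha}}=\kappa^2.
\]
The last equality follows from \eqref{eq:kappa} and from the formula
\[
\E S^{-s}=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\,\E\ee^{-tS}\,\dd t=\frac{\Gamma(1+2s/\alpha)}{\Gamma(1+s)\,\Gamma(1-\alpha/2)^{2s/\alpha}}.
\]

\emph{Conclusion.} We have $(YY^*)^{-1}=n^2B(I-B)^{-1}$. The nonzero eigenvalues of $\Theta$ are thus those of $(\kappa^2n)^{-1}\hat B(I-B)^{-1}$. As $\|B\|\leq\Tr B=\oP(1)$, the first two claims follow. Moreover, with high probability $\|B\|\leq1/2$, which means that $YY^*\geq n^{-2}I$. In that case $(Y^*Y)^+\leq2n^2A$. Since also $P\leq A$, we get $P_{jj}+\Theta_{jj}\leq(1+2m/\kappa^2)a_j$. The third claim follows from $\sum_ja_j^2=\OP(m^2/n)$.\qed

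\section{Lemmas on quadratic forms}\label{se:forms}

In this section, $x$ is a vector of at most $n$ independent copies of $\xi/n^{1/\alpha}$, and the matrices are positive semidefinite over $\F$. The statements also apply to $\bar\xi$, which satisfies \ref{C1}--\ref{C2}. We will use that, for $t>0$,
\begin{equation}\label{eq:trunc}
\P\bigl(\max_i|x(i)|>t\bigr)\leq Ct^{-\alpha},\qquad\E\bigl[|x(i)|^2;\,|x(i)|\leq t\bigr]\leq Ct^{2-\alpha}/n.
\end{equation}
The truncated coordinates are centered, by symmetry.

\begin{lemma}[Tails]\label{le:tails}
Let $H$ be a deterministic matrix.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $L\geq1$, we have $\P(x^*Hx>L\Tr H/n)\leq CL^{-\alpha/2}$.
\item There is a constant $C_0$ with the following property. Assume that $H\leq I$, and that at least $\theta n$ diagonal entries of $H$ are at least $b$, where $n^{-1/2}\leq\theta\leq1$ and $\theta nb\geq C_0$. Then, for all $\eta\geq1/n$,
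\[
\E(\eta^2+x^*Hx)^{-2}\leq C\theta^{-4/\alpha}b^{-2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), truncate at $t=\sqrt L$ and use \eqref{eq:trunc} and Markov's inequality.

For (b), let $\Phi(s)=\E\exp(\ii\operatorname{Re}(\bar s\xi))$ for $s\in\F$. By symmetry and \ref{C2}, for small $s$,
\[
1-\Phi(s)\geq c|s|^2\,\E\bigl[|\xi|^2;\,|s\xi|\leq1\bigr]\geq c|s|^\alpha.
\]
Since $\xi$ has a density, $|\Phi|$ is bounded away from $1$ outside any neighborhood of $0$. Hence $|\Phi(s)|\leq\exp(-c\min(|s|^\alpha,1))$ for all $s$.

Let $g$ be a centered Gaussian vector over $\F$ with covariance $H$, circular if $\F=\C$. Let $\mathcal I=\{i:H_{ii}\geq b\}$, and put $h_i=g_i/\sqrt{H_{ii}}$ for $i\in\mathcal I$. Write $\langle\cdot\rangle$ for the average over $\mathcal I$, and set $F=\langle\min(|h_i|^2,1)\rangle$. Then, for $t>0$,
\begin{equation}\label{eq:laplace}
\E\ee^{-tx^*Hx}=\E\prod_i\Phi\bigl(\sqrt{2\beta t}\,g_in^{-1/\alpha}\bigr)\leq\E\exp\bigl(-c\,\theta\min((tb)^{\alpha/2},n)\,F\bigr).
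\end{equation}

We claim that $\E F^{-d}\leq C$ for $d=8+8/\alpha$, if $C_0$ is large enough. Since $|h|^2\leq\min(|h|,1)(1+|h|^2)$, the Cauchy--Schwarz inequality gives
\[
F^{-1}\leq\langle|h_i|^2\rangle^{-2}\,\langle(1+|h_i|^2)^2\rangle.
\]
The last average has bounded moments of every order, by Minkowski's inequality. The variable $\langle|h_i|^2\rangle$ is a Gaussian quadratic form whose eigenvalues $\nu_k$ sum to $1$ and satisfy $\nu_k\leq1/(b|\mathcal I|)\leq1/C_0$. By concavity of the logarithm, its Laplace transform at $t$ is
\[
\prod_k\Bigl(1+\frac{2t\nu_k}\beta\Bigr)^{-\beta/2}\leq\Bigl(1+\frac{2t}{\beta C_0}\Bigr)^{-\beta C_0/2}.
\]
Its negative moment of order $4d$ is thus bounded when $C_0>8d$, and the claim follows.

Consequently \eqref{eq:laplace} is at most $C\min(1,(\theta(tb)^{\alpha/2})^{-d})+C(\theta n)^{-d}$. Multiply by $t\ee^{-t\eta^2}$ and integrate over $t>0$. The first term gives at most $C\theta^{-4/\alpha}b^{-2}$. The second gives at most $C\eta^{-4}(\theta n)^{-d}\leq C$. As $\theta,b\leq1$, this pro(b) is complete.
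\end{proof}

Let $S$ be the positive stable variable with $\E\ee^{-tS}=\exp(-\Gamma(1-\alpha/2)t^{\alpha/2})$. For a matrix $H$, set
\[
\zeta(H)=\Bigl(\frac1n\sum_iH_{ii}^{\alpha/2}\Bigr)^{2/\alpha}\leq\frac{\Tr H}n.
\]

\begin{lemma}[Law of large numbers]\label{le:lln}
Let $x_1,\dots,x_N$ be independent copies of $x$, with $N\to\infty$. For $I\subset\{1,\dots,N\}$ with $|I|\leq2$, let $H^I$ be a symmetric function of ${(x_i)}_{i\notin I}$ that depends on $I$ only through this family. Assume that $H^I$ increases with $I$ and that, with $H=H^\emptyset$,
\[
\Tr H^{12}=\OP(n),\qquad\|H^{12}\|_{\HS}=\oP(n),\qquad\Tr(H^{12}-H)=\oP(n).
\]
Then $x_1^*H^{12}x_2=\oP(1)$ and, for every continuous function $f$ on $[0,\infty]$,
\[
\frac1N\sum_{i=1}^Nf(x_i^*H^ix_i)-\E_Sf(\zeta(H)S)=\oP(1).
\]
\end{lemma}

\begin{proof}
Condition on $H^{12}$ and truncate $x_1$ and $x_2$ at a fixed level $t$. By \eqref{eq:trunc}, the variable $x_1^*H^{12}x_2$ and the off-diagonal parts of $x_1^*H^{12}x_1$ and $x_2^*H^{12}x_2$ then have second moments at most $C_tn^{-2}\|H^{12}\|_{\HS}^2$. Letting $t\to\infty$ after $n\to\infty$, all three are $\oP(1)$.

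For the diagonal parts, \ref{C2} gives $1-\E\ee^{-s|\xi|^2}\sim\Gamma(1-\alpha/2)s^{\alpha/2}$ as $s\to0$. Moreover $\max_iH^{12}_{ii}=\OP(n)=\oP(n^{2/\alpha})$. Hence, for fixed $t>0$ and $i=1,2$,
\[
\E\bigl[\exp(-tx_i^*H^{12}x_i)\bigm|H^{12}\bigr]=\exp\bigl(-\Gamma(1-\alpha/2)(t\zeta(H^{12}))^{\alpha/2}\bigr)+\oP(1).
\]

By Lemma \ref{le:tails}(a), we have $x_i^*(H^{12}-H^i)x_i=\oP(1)$ for $i=1,2$. By subadditivity and Jensen's inequality,
\[
0\leq\zeta(H^{12})^{\alpha/2}-\zeta(H)^{\alpha/2}\leq\bigl(n^{-1}\Tr(H^{12}-H)\bigr)^{\alpha/2}=\oP(1).
\]
Set $\Delta_i=\exp(-tx_i^*H^ix_i)-\E_S\ee^{-t\zeta(H)S}$. Since $x_1$ and $x_2$ are independent given $H^{12}$, the last three estimates show that $\E[\Delta_1\Delta_2]\to0$. By exchangeability, $N^{-1}\sum_i\Delta_i\to0$ in $L^2$. This is the claim for $f(s)=\ee^{-ts}$, and the Stone--Weierstrass theorem gives the general case.
\end{proof}

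\end{document}
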